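\documentclass{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnj}[thm]{Conjecture}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof} }{\hfill $\Box$ \end{trivlist}}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\P{\mathbb P}
\def\O{\mathcal O}\def\H{\mathrm H}\def\HH{\mathbb H}
\def\Sym{\mathrm{Sym}}\def\NS{\mathrm{NS}}\def\Pic{\mathrm{Pic}}

\begin{document}

\title{On Lagrangian fibrations of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X\to\P^n$ be a Lagrangian fibration with $b_2(X)\geq5$, very general among its deformations. We assume nothing about its fibres. For all sufficiently large $n$ we prove that the discriminant has degree at least $6n+6$. Up to a Tate--Shafarevich deformation and a birational map, $X$ is a Debarre system if equality holds, and a Beauville--Mukai system otherwise. In particular $X$ is deformation equivalent to a generalized Kummer variety or to a Hilbert scheme of points on a K3 surface.
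\end{abstract}

\section{Introduction}

A compact K\"ahler manifold $X$ is irreducible holomorphic symplectic if it is simply connected and its holomorphic two-forms are the multiples of a symplectic form $\sigma$. By a {\em Lagrangian fibration\/} we mean a surjective morphism $\pi:X\to\P^n$ with connected fibres, where $\dim X=2n$. The smooth fibres are Lagrangian abelian varieties, and the singular fibres lie over a hypersurface $\Delta$.

Two constructions work in every dimension. A linear system of curves on a K3 surface gives a Beauville--Mukai system~\cite{beauville}, and one on an abelian surface gives a Debarre system~\cite{debarre}. Sawon~\cite{sawon1} conjectured that a Lagrangian fibration by Jacobians must be a Beauville--Mukai system, which is a theorem of Markushevich~\cite{markushevich} for $n=2$. For the compactified Jacobian of a family of integral Gorenstein curves, he proved that $\deg\Delta\geq4n+2$ and that the conjecture holds if $\deg\Delta>4n+20$. Further cases with $n\leq5$ are treated in~\cite{sawon2}.

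One would like a statement with no curves in the hypothesis.
\begin{cnj}\label{conjecture}
For $n\geq6$, every Lagrangian fibration deforms to one that is birational to a Beauville--Mukai system or a Debarre system.
\end{cnj}
We prove this when $n$ is sufficiently large and $b_2(X)\geq5$. More precisely (Theorem~\ref{main}), after a very general deformation
\begin{enumerate}
\item $\deg\Delta\geq6n+6$, and in the case of equality $X$ is a twisted Debarre system,
\item if $\deg\Delta>6n+6$ then $X$ is a twisted Beauville--Mukai system.
\end{enumerate}
There is no condition on the polarization or on the singular fibres. Together with the recent proofs of the SYZ conjecture, this classifies irreducible holomorphic symplectic manifolds of large dimension with $b_2\geq5$ up to deformation (Corollary~\ref{classification}). We do not compute the bound on $n$, and we do not treat $b_2=4$.

The closest earlier results characterize the $K3^{[n]}$ type. Debarre, Huybrechts, Macr\`\i, and Voisin~\cite{dhmv} did this for fourfolds by a numerical condition. Fu, Wang, and Zheng~\cite{fwz} showed that $b_2=23$ suffices in dimensions four and six. For $n\geq10$, it is shown in~\cite{betti} that $b_2\leq23$, with equality only for the $K3^{[n]}$ type. Root systems and curves in the fibres also appear in that paper; we do not use its results.

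Like Hurtubise~\cite{hurtubise} and Sawon, we obtain a surface as the space of leaves of a characteristic foliation. We find the rational curves in the leaves among the sections of the fibration over lines in $\P^n$. These sections form a local system with finite monodromy, which we study through Brylinski's Radon transform~\cite{brylinski}; compare Kr\"amer's Weyl groups of Gauss maps~\cite{kraemer}. This shows that the fibres are isogenous to the non-constant parts of Jacobians or of Prym varieties. The known Prym systems, such as those of~\cite{mt,asf}, are singular. We show that in large dimension this cannot be repaired by an isogeny or a change of torsor.

\section{Preliminaries}

Throughout, $P=\P^n$ and $h=\pi^*\O(1)$. The integer $n$ is large, and {\em bounded\/} means bounded by an absolute constant.

\subsection{The Beauville--Mukai and Debarre systems}

Let $S$ be a K3 or abelian surface with a very ample line bundle $L$, with $|L|\cong\P^n$. Let $v=(0,L,\chi)$ with $\chi\neq0$. Take the moduli space of semistable sheaves with Mukai vector $v$ for a generic polarization, and if $S$ is abelian take a fibre of its Albanese map. The result is fibred over $|L|$. Its general fibre is $\Pic^jC$, respectively a fibre of the sum map $\Pic^jC\to S$.

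For primitive $v$ this is the {\em Beauville--Mukai\/}, respectively {\em Debarre\/}, system. It is of $K3^{[n]}$, respectively generalized Kummer, type~\cite{yoshioka}. Its discriminant is the dual variety of $S$, of degree $e(S)+3L^2$, which is $6n+18$, respectively $6n+6$. If $v$ is not primitive and $n>5$, the space is singular, terminal, and locally factorial~\cite{kls,pr}. It is then not birational to an irreducible holomorphic symplectic manifold~\cite{namikawa}.

\subsection{Very general fibrations}

The fibration deforms with the pair $(X,h)$~\cite{matsushita2}. We call it {\em very general\/} if $X$ is projective of Picard number two and its period is very general subject to this. From now on we assume that this holds. The transcendental lattice $T_X$ then has rank $b_2-2$, and the only algebraic classes orthogonal to $h$ are the multiples of $h$.

Let $\Lambda=\H_1(X_b,\Z)$ for a smooth fibre, let $V=\Lambda\otimes\Q$, and let $\langle\,,\rangle$ be a polarization. Each $\gamma\in V_\C$ defines a multivalued closed one-form $\eta_\gamma=\int_\gamma\sigma$ on $P\setminus\Delta$. The smooth fibres are torsors under the abelian scheme $A=T^*P/\Lambda$. We use the following facts.
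\begin{itemize}
\item $R^i\pi_*\O_X\cong\Omega^i_P$~\cite{matsushita1}. In codimension one these are the canonical extensions of the Hodge bundles~\cite{kollar}.
\item The preimage of each prime divisor of $P$ is irreducible, by our assumption on $\NS(X)$. It is reduced, because there are no multiple fibres in codimension one~\cite{kos,kv2}. By Hwang and Oguiso~\cite{ho}, the general singular fibres therefore have type I, II, III, or IV.
\item Let $\tau$ be the monodromy around a component of $\Delta$. In type I it is a transvection. In the other types $\tau-1$ has rank two, and $\tau$ has eigenvalues $e^{\pm2\pi i\kappa}$. Here $\kappa=5/6$, $3/4$, or $2/3$ is the smallest exponent of the vanishing periods. We put $\kappa=1$ in type I.
\item Over an open set $P'$ whose complement has codimension two, the smooth locus of $\pi$ is a torsor under the N\'eron model of $A$~\cite{kim}.
\end{itemize}
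We call $\Lambda\cap(\tau-1)V$ a {\em vanishing lattice\/}.

\begin{lem}\label{generate}
The vanishing lattices generate $\Lambda$.
\end{lem}

\begin{prf}
Otherwise some non-zero $\chi:\Lambda\to\Z/p$ kills all of them. The first homology of a general singular fibre is the quotient of $\Lambda$ by a subgroup of the vanishing lattice. So $\chi$ is a section of $R^1\pi_*\Z/p$ over $P'$. Since $\pi^{-1}(P')$ is simply connected, $d_2\chi$ generates $\H^2(P',\Z/p)$. Hence $h=N^{\otimes p}$ for a line bundle $N$.

We conclude in the manner of Kamenova and Verbitsky~\cite{kv1}. The bundle $N$ is not pulled back from $P$, so it is non-trivial and torsion on a general fibre. The sheaves $R^i\pi_*N$ are torsion-free~\cite{kollar}, hence zero. But $N$ is isotropic, so $\chi(X,N)=n+1$.
\end{prf}

\begin{lem}\label{simple}
Every subgroup of finite index in the monodromy group acts irreducibly on $V_\C$. In particular the very general fibre is simple.
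\end{lem}

\begin{prf}
Decompose $V_\C$ into irreducible complex variations of Hodge structure. This decomposes $\Omega^1_P$, which is indecomposable. So either $V_\C$ is irreducible, or its two Hodge summands are flat and irreducible. In the second case the monodromy group is finite. It acts irreducibly on $\C^n$ and is generated by complex reflections of order at least three. By Shephard and Todd this forces $n\leq4$.

Thus $V_\C$ is irreducible, and the identity component of the algebraic monodromy group is non-trivial and semisimple. Its isotypic components have dimension at least two. A generator $\tau$ permuting them non-trivially would be an involution, so there is only one. Write $V_\C=V_1\otimes V_2$, where $V_2$ is the multiplicity space, and $\tau=\tau_1\otimes\tau_2$. If one factor of $\tau$ is not scalar, the rank of $\tau-1$ is at least the dimension of the other space. So $\dim V_2>1$ would give $\dim V\leq4$.
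\end{prf}

\subsection{Circle actions}

For $b\in P$, let $\Lambda_b$ be generated by the vanishing lattices in a small ball $U$ around $b$. The next lemma will exclude Prym systems.

\begin{lem}\label{circle}
Suppose that $\gamma\in\Lambda$ is invariant under the local monodromy at $b$ and orthogonal to all invariant vectors. Then $\gamma\in\Lambda_b$.
\end{lem}

\begin{prf}
Put $X_U=\pi^{-1}(U)$. The set $U\cap P'$ has no cohomology in degrees one and two, and $X$ is smooth. So $\H^1(X_U,R)=\H^0(U\cap P',R^1\pi_*R)$ for any coefficient group $R$. Hence $\H^1(X_b,\Q)$ is the space of invariants, and every character of $\Lambda/\Lambda_b$ extends to $\H_1(X_U,\Z)$. It is enough to show that $\gamma$ vanishes in the latter group.

The form $\eta_\gamma$ is single-valued and extends to $U$. Its Hamiltonian vector field $v$ generates a circle action on $X_U$ whose orbits have class $\gamma$. We find a fixed point by Frankel's method. Let $\omega$ be an invariant K\"ahler form. The class of $i_v\omega$ is a multiple of $\langle\gamma,\cdot\rangle$.

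Along an arc through $b$, the space $\H^1(X_b)$ is a mixed Hodge substructure of the limit, with weights at most one. The polarization is non-degenerate on its weight one quotient. So $[i_v\omega]$ has weight zero, and $i_v\omega=df$ on an equivariant resolution of a component of $X_b$. At a maximum of $f$ we have $\omega(v,Jv)=0$. Thus $v$ vanishes at the image point.
\end{prf}

\subsection{Hyperplanes in the discriminant}

Suppose that $\Delta$ contains a hyperplane $H$, given by $t=0$ in affine coordinates. There is an eigenvector $e\in(\tau-1)V_\C$ with
$$\eta_e=t^{\kappa-1}\bigl(u\,dt+O(t)\bigr),$$
where $u$ is a non-zero multivalued function on $H\setminus\mathrm{Sing}\,\Delta$. In type I we take $e$ to be the primitive vanishing cycle $\delta$. Monodromy along $H$ preserves the vanishing lattice and commutes with $\tau$. So it multiplies $e$ by twelfth roots of unity.

\begin{lem}\label{hyperplane}
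\begin{enumerate}
\item The function $u^{-12}$ defines a holomorphic section of $\O_H(12\kappa)$.
\item In type I, if this section does not vanish at $p\in H$, then $\delta$ is invariant under the local monodromy at $p$.
\end{enumerate}
\end{lem}

\begin{prf}
For the first part we must show that $u^{-1}$ is locally bounded. In type I, the numbers $\pm2\pi i/u$ are the non-zero eigenvalues of the Hamiltonian field of $t$ at its zeros. They are bounded because $\pi$ is proper.

In the other types, the Hodge metric on $\Omega^1_P$ is seminegative, and local sections have bounded norm in codimension one. Near a general point of $H$ we have $\|dt\|\sim c|t|^{1-\kappa}/|u|$ with $c$ constant. So $\log\|dt\|-(1-\kappa)\log|t|$ extends as a plurisubharmonic function in codimension one, and then everywhere. In particular it is locally bounded above.

For the second part, choose a point over $p$ in the closure of the critical locus over $H$. Zung~\cite{zung} proved that an analytically integrable Hamiltonian has a convergent Birkhoff normal form at an equilibrium. So there are Darboux coordinates in which $a=2\pi i\,x_1y_1$ commutes with every function from $P$. The zeros of $dt$ lie in $\{x_1=y_1=0\}$ and have codimension two. It follows that $a/t$ is a unit.

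The flow of $a$ is vertical and periodic, so $da=\eta_\gamma$, where $\gamma$ is the class of the orbit. Take a slice through our point that is finite over a neighbourhood of $p$. Its points over a general $b$ give a finite orbit of such classes $\gamma$ under the local monodromy. Each $\eta_\gamma$ tends to a non-zero multiple of $dt$ along $H$, so each $\gamma$ is a multiple of $\delta$. Thus $\delta$ is invariant up to sign, and $(a/t)^2$ descends to a unit near $p$. This unit has a square root, so the sign is trivial.
\end{prf}

\begin{lem}\label{nonlinear}
Some component of $\Delta$ is not a hyperplane.
\end{lem}

\begin{prf}
Suppose not, and fix a component $H$. Then $u^{-12}$ is a product of at most twelve linear forms. Take a common zero $b$ of these forms as the origin. Near $b$ the set $\Delta$ is a cone, and $u(\epsilon z)=\epsilon^{-\kappa}u(z)$.

For general $z\in H$ and small fixed $\rho$, the disc $D_\epsilon=\{\epsilon(t,z):|t|\leq\rho\}$ meets $\Delta$ only at $t=0$. On it $\eta_e=t^{\kappa-1}f_\epsilon(t)\,dt$, where $f_\epsilon$ is holomorphic and $f_\epsilon(0)=u(z)$. So the integral of $|\eta_e|^2$ over $\rho/2\leq|t|\leq\rho$ is bounded below as $\epsilon\to0$. On this annulus the Hodge norm of $e$ grows at most like a power of $|\log\epsilon|$, by Schmid's estimates. Hence the area of $D_\epsilon$ in the Hodge metric is at least $|\log\epsilon|^{-N}$ for some $N$.

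This area is a constant times $\int\sigma\bar\sigma\omega^{n-1}$ over $\pi^{-1}(D_\epsilon)$, for a K\"ahler form $\omega$. By \L ojasiewicz's inequality, $\pi^{-1}(D_\epsilon)$ lies within distance $r=\epsilon^c$ of the $n$-dimensional fibre $X_b$, for some $c>0$. So it is covered by $O(r^{-2n})$ balls of radius $r$. It is part of an $(n+1)$-dimensional subvariety of fixed degree, so it has volume $O(r^{2n+2})$ in each ball. The area is therefore $O(\epsilon^{2c})$, a contradiction.
\end{prf}

\section{Statement of the theorem}

A class in $\H^1(P,\Omega^1_P)$ reglues $X$ by local translations. The result is a {\em Tate--Shafarevich deformation\/} of $X$. If the class comes from $T_X\otimes\Q\subset\H^1(P,R^1\pi_*\Q)$, it is again a projective irreducible holomorphic symplectic manifold~\cite{abasheva}. We call $X$ a {\em twisted\/} Beauville--Mukai or Debarre system if such a deformation is birational over $P$ to one of these systems.

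\begin{thm}\label{main}
There is an integer $n_0$ with the following property. Let $X\to\P^n$ be a very general Lagrangian fibration with $n\geq n_0$ and $b_2(X)\geq5$. Then
\begin{enumerate}
\item $\deg\Delta\geq6n+6$, and if equality holds then $X$ is a twisted Debarre system,
\item if $\deg\Delta>6n+6$ then $\deg\Delta=6n+18$ and $X$ is a twisted Beauville--Mukai system.
\end{enumerate}
\end{thm}

\begin{cor}\label{classification}
An irreducible holomorphic symplectic manifold of dimension $2n\geq2n_0$ with $b_2\geq5$ is of $K3^{[n]}$ type or of generalized Kummer type.
\end{cor}

\begin{prf}
By Meyer's theorem there is a non-zero integral isotropic class. Up to sign it becomes nef on a projective deformation. It is then semiample~\cite{em,openai1}, and the base of the resulting fibration is $\P^n$~\cite{openai2}. Apply Theorem~\ref{main}, and Huybrechts' theorem that birational irreducible holomorphic symplectic manifolds are deformation equivalent.
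\end{prf}

The results of~\cite{em,openai1,openai2} are used only in this corollary.

\section{The proof of Theorem~\ref{main}}

\subsection{Outline}

The sections of $A$ over a general line span a representation $M$ of a finite group $W$. Each $\lambda\in M$ defines a two-form on a cover of the Grassmannian of lines. Its characteristic foliation gives a family of linear subspaces of $P$. We use the local monodromy of $M$ to find $\lambda$ for which these are hyperplanes (Sections 4.2--4.5).

The space of leaves is then a surface $S$, which maps to the dual space $P^\vee$ with degree one or two onto its image. We prove that $K_S$ is trivial (Section 4.6). Lemma~\ref{circle} excludes degree two unless the image is a scroll (Section 4.7). Finally we determine the torsor $X$, which excludes scrolls and identifies the system (Section 4.8).

\subsection{Sections over lines}

Let $G$ be the Grassmannian of lines in $P$. For general $\ell\in G$ put $\HH=\H^1(\ell,j_*V)$, the middle Leray piece of $\H^2(\pi^{-1}\ell,\Q)$. Since $h^1(\Omega^1_P|_\ell)=1$, this polarized Hodge structure has $h^{2,0}=1$. Hence
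$$\HH=(T_X\otimes\Q)\oplus M,$$
where $M$ is the space of Hodge classes. By the Lefschetz theorem on $(1,1)$-classes, $M=A(\C(\ell))\otimes\Q$.

The intersection form is definite on $M$, so its monodromy group $W$ over $G$ is finite. By the invariant cycle theorem, an invariant vector of $M$ comes from an algebraic class on $X$ orthogonal to $h$. So $M^W=0$, and every rational section of $A$ over $P$ is torsion. Let $\tilde G\to G$ be a smooth projective equivariant model of the Galois cover with group $W$.

Let $\Pi\subset P$ be a general plane and $\Pi^\vee\subset G$ its dual. The monodromy group over $\Pi^\vee$ is normal in $W$, since $\Pi^\vee$ is a general fibre of the projection $(\ell,\Pi)\mapsto\Pi$. It contains an inertia group of each branch divisor, since divisors in $G$ are ample. As $G$ is simply connected, it equals $W$.

The Radon transform is an equivalence between perverse sheaves on a projective space and on its dual, modulo constant sheaves~\cite{brylinski}. Apply it to the intermediate extension of $V|_\Pi$, which is simple by Lemma~\ref{simple}. The transform is semisimple with general stalk $\HH$. So $M$ is zero or absolutely irreducible.

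\subsection{Local monodromy}

Put $\Delta_\Pi=\Delta\cap\Pi$. The local system $M$ can ramify only along the duals of the non-linear components of $\Delta_\Pi$, and along the lines $p^\vee$ for $p\in\mathrm{Sing}\,\Delta_\Pi$. For an open disc $D\subset\ell$, let $\HH_D$ be the image of $\H^1_c(D,j_*V)$ in $\HH$. Disjoint discs give orthogonal subspaces.

When $\ell$ goes around a simple tangent, two points of $\ell\cap\Delta$ with the same monodromy $\tau$ make a half twist inside a disc $D$. This acts on $\H^1_c(D,j_*V)\cong(\tau-1)V$ as $-\tau^{\pm1}$, without fixed vectors. So the monodromy on $M$ is a reflection in type I. In the other types it is a rotation of a plane, of order $3$, $4$, or $6$. By Lemma~\ref{nonlinear} such elements exist, and $M\neq0$.

Let $W_0$ be the normal subgroup generated by all these elements. It is a product of irreducible real groups acting on orthogonal rational summands
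$$M=M_1\oplus\cdots\oplus M_s.$$
We call the summands {\em blocks\/}. The group $W$ permutes them transitively through a quotient $\overline W$, which is generated by the monodromies $g_p$ around the lines $p^\vee$. Each $p$ lies on a component $\Sigma$ of $\mathrm{Sing}\,\Delta$ of codimension two in $P$. Call $p$ {\em tame\/} if $\deg\Sigma>12$.

\begin{lem}\label{commute}
Let $p_1^\vee,p_2^\vee,\ldots$ be the lines through a point $\ell_0\in\Pi^\vee$, and let $g_i$ be standard local monodromies around them. For $i\neq j$ the rank of $(g_i-1)(g_j-1)$ is at most two. It is zero if $p_i$ or $p_j$ is tame.
\end{lem}

\begin{prf}
Take $\ell$ near $\ell_0$, with disjoint discs $D_i$ around the points near $p_i$. If $\ell_0\not\subset\Delta$ then $(g_i-1)\HH\subset\HH_{D_i}$, and the products vanish.

Otherwise $\ell_0=H\cap\Pi$ for a hyperplane $H\subset\Delta$. Place $x=\ell\cap\ell_0$ outside the discs, and join it to them by disjoint paths. Enlarge $D_i$ to a disc $D_i^+$ containing its path. Then $(g_i-1)\HH\subset\HH_{D_i^+}$. Cutting from $x$ to the boundary gives an exact sequence
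$$\H^1_c(D_i,j_*V)\longrightarrow\H^1_c(D_i^+,j_*V)\stackrel{c}{\longrightarrow}V/V^\tau.$$
Since $D_i$ is disjoint from $D_j^+$, the rank is at most two.

Let $p_i$ be tame. Then $u^{-12}(p_i)\neq0$ by Lemma~\ref{hyperplane}. We show that $(g_i-1)\HH\subset\HH_{D_i}$. In type I, the cycle $\delta$ is invariant near $p_i$. So $c$ is the map to $\H^1_c(D_i^+\setminus x,\Q)$ induced by $\langle\cdot,\delta\rangle$, and it is $g_i$-invariant. Hence $(g_i-1)^2\HH\subset\HH_{D_i}$, which suffices because $g_i$ has finite order.

In the other types $u$ is single-valued near $p_i$, so every $\gamma\in(\tau-1)V$ is invariant along $\partial D_i$. The rational class $\partial D_i\otimes\gamma\in\HH$ has square zero. Its period is zero, since $\eta_\gamma$ has a primitive vanishing on $H$. So it lies in the definite space $M$, and is zero. Intersection with these classes detects $c$, because $\tau-1$ is invertible and $\langle\,,\rangle$ is non-degenerate on $(\tau-1)V$. Thus $c=0$.
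\end{prf}

\begin{lem}\label{blocks}
The $g_p$ with $p$ tame generate a normal subgroup of $\overline W$ of order at most two. If $\dim M_1\geq5$ then $s\leq2$.
\end{lem}

\begin{prf}
Consider the tame points for the first statement, and all points for the second. In both cases the image $\bar g_p$ is central in each local monodromy group along $p^\vee$. For the second statement this holds because $[g_i,g_j]-1$ has rank at most four, so the commutator cannot move a block.

We now follow Abhyankar~\cite{abhyankar}. In the Galois cover of $\Pi^\vee$ with group $\overline W$, the preimage of $p^\vee$ is connected. Components that meet have the same inertia group. So $\langle\bar g_p\rangle$ is normal, and $\bar g_p$ is either trivial or fixes no block.

Suppose that one of these elements is non-trivial. Then so is a second one: tame points come in large conjugate sets, and the complement of one line is simply connected. Let $g,g'$ be the two monodromies near the intersection of their lines. If $gg'$ moved a block, the endomorphism $(g-1)(g'-1)$ would be injective on that block, contrary to Lemma~\ref{commute}. So $\bar g\bar g'=1$. The same applies to $g^{-1}$, so $\bar g=\bar g'$ has order two.
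\end{prf}

\subsection{The characteristic foliations}

The generic fibre of $X$ is a torsor of finite order, so it maps to $A$ by multiplication. The trace of $\sigma$ is a symplectic form $\sigma_A$ with Lagrangian fibres, holomorphic on any smooth compactification. Pulling it back by sections is additive. Indeed the error term is its restriction to the zero section, a holomorphic two-form on $P$.

After clearing denominators, $\lambda\in M$ defines a point $s_\lambda(\ell,b)\in A_b$ for general $\ell\in\tilde G$ and $b\in\ell$. The form $s_\lambda^*\sigma_A$ descends along the lines to a holomorphic two-form $\sigma_\lambda$ on $\tilde G$, linear in $\lambda$.

Write $T_\ell G=\mathcal U^*\otimes\mathcal Q$. For each $b\in\ell$, the form $\sigma_\lambda$ vanishes on the variations of $\ell$ that fix $b$. So it is given by a quadratic form $\psi_\lambda$ on $\mathcal Q$. If $v\in\mathcal Q$ is a variation fixing $b$, then up to a non-zero factor
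\begin{equation}\label{derivative}
ds_\lambda(v)=\psi_\lambda(v,\cdot)\in\mathcal Q^*\subset T_b^*P=T_0A_b.
\end{equation}
Let $k(\lambda)$ be the generic rank of $\psi_\lambda$ and $N_\lambda\subset\mathcal Q^*$ its image. This is a space of linear forms, which cuts out a linear subspace $P_\lambda\supset\ell$.

\begin{lem}\label{leaves}
Put $k=k(\lambda)$. There is a variety $Z$ of dimension $2k$, parametrizing subspaces $P_z$ of codimension $k$, such that $\tilde G/W_\lambda$ is birational to $\{(z,\ell):\ell\subset P_z\}$. The form $\sigma_\lambda$ descends to a generically symplectic form on $Z$. The point $s_\lambda(\ell,b)=s(z,b)$ depends only on $z$ and $b$. In particular $k>0$ if $\lambda\neq0$.
\end{lem}

\begin{prf}
In an affine chart of $G$ we have $\sigma_\lambda=\sum\psi_{ab}\,dx^a\wedge dy^b$. Closedness says that $\partial\psi_{ab}/\partial x^c$ and $\partial\psi_{ab}/\partial y^c$ are totally symmetric. Let $v,w$ be sections of $\ker\psi$. For either kind of derivative,
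$$\psi(\partial_vw,e)=-(\partial_v\psi)(w,e)=-(\partial_e\psi)(v,w)=0.$$
So $\ker\psi$ is constant along the leaves of $\ker\sigma_\lambda$. Each leaf is locally the Grassmannian of lines in a fixed $P_\lambda$.

By~(\ref{derivative}), along a leaf $s_\lambda$ depends locally only on $b$. It therefore defines an irreducible multisection of $A$ over $P_\lambda$, which contains a section over a general line. By Bertini's theorem it is a rational section. The points of $\tilde G/W_\lambda$ over $\ell$ are distinguished by their sections, so the leaf is birational to the Grassmannian of lines in $P_\lambda$. Take $Z$ to be the space of leaves.
\end{prf}

Since $M$ is absolutely irreducible, $\lambda\mapsto\sigma_\lambda$ is injective on $M_\C$. Write $N_z$ for the space of linear forms vanishing on $P_z$, and $\bar Z$ for the variety of subspaces $P_z$.

\begin{lem}\label{position}
Let $\lambda\neq0$.
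\begin{enumerate}
\item Let $z$ and $b\in P_z$ be very general. There is no curve through $z$ along which the spaces $P_{z'}$ contain a common line through $b$.
\item If $jk(\lambda)<n$, then at a general $\ell$ some $j$ of the spaces $N_{w\lambda}$, $w\in W$, are linearly independent.
\end{enumerate}
\end{lem}

\begin{prf}
The map $s$ is generically an immersion, because it is compatible with projection to $P$ and pulls $\sigma_A$ back to the form on $Z$. So $Z_b=\{z:b\in P_z\}$ is Lagrangian in $Z$. Its image in $A_b$ has dimension $k(\lambda)$ and tangent spaces $N_z$. A curve as in the first statement would generate a proper non-zero abelian subvariety, contrary to Lemma~\ref{simple}.

In a simple abelian variety, dimensions add under sums of subvarieties until they reach $n$. So $N_{z_1},\ldots,N_{z_j}$ are independent for general $z_i\in Z_b$. The tuples $(z_1,\ldots,z_j,\ell)$ with $b\in\ell\subset\bigcap P_{z_i}$ thus depend on $n-1$ parameters. By the first statement their projection to the lines through $b$ is generically finite, so it is dominant.
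\end{prf}

\begin{lem}\label{covariants}
For $k\geq2$, the map $\Sym^kM\to\H^0(\tilde G,\Omega^{2k})$ kills every subrepresentation isomorphic to $M$.
\end{lem}

\begin{prf}
Let $\tilde\Pi\subset\tilde G$ be the preimage of $\Pi^\vee$. The multiplicity of $M$ in $\H^0(K_{\tilde\Pi})$ is $h^{2,0}$ of $\mathrm{IH}^2(\Pi^\vee,M)$. By the decomposition theorem on the flag variety of $\Pi$, this Hodge structure is a summand of $\mathrm{IH}^3(\Pi,V)(1)\oplus\mathrm{IH}^1(\Pi,V)$. By the Lefschetz theorems both terms embed in $\HH$. So the multiplicity is at most two.

At each point the forms in question lie in the $\mathrm{SL}(\mathcal U)$-invariant part of $\bigwedge^{2k}(\mathcal U\otimes\mathcal Q^*)$, which is irreducible under $\mathrm{GL}(\mathcal Q)$. So a non-zero one restricts non-trivially to the preimage $G'$ of the Grassmannian of lines in a general $\P^{k+1}\supset\Pi$. By adjunction $K_{G'}|_{\tilde\Pi}=K_{\tilde\Pi}(1-k)$. A non-zero copy of $M$ would thus give multiplicity at least $h^0(\O_{\Pi^\vee}(k-1))\geq3$.
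\end{prf}

\subsection{A family of hyperplanes}

\begin{lem}\label{large}
The dimension of $M_1$ tends to infinity with $n$.
\end{lem}

\begin{prf}
Suppose that it is bounded. Let $M'$ be the sum of the one or two blocks in the orbit of $M_1$ under the subgroup of Lemma~\ref{blocks}. Then $M$ is induced from $M'$. The stabilizer of $M'$ acts on it through a group $W'$, of bounded order by Minkowski's theorem. Choose $\lambda\in M'$ with trivial stabilizer in $W'$.

If $f\in\Sym M'$ is a homogeneous invariant of positive degree, then $x\mapsto fx$ induces a $W$-map $M\to\Sym M$. By Lemma~\ref{covariants}, $f\lambda$ gives the zero form. The power $\lambda^{|W'|}$ lies in the ideal generated by such invariants. So $k=k(\lambda)\leq|W'|$ is bounded.

Every $\sigma_\mu$ with $\mu\in M'$ descends to $\tilde G/W_\lambda$. It descends further to $Z$, because the leaves are rational. So $P_\lambda$ depends only on $\ell$ and $M'$. Hence the cover
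$$\{(z,\ell)\in\bar Z\times G:\ell\subset P_z\}\longrightarrow G$$
can be branched only along divisors of lines meeting some $\Sigma$ with $\deg\Sigma\leq12$.

Resolve $\bar Z$. The Jacobian determinant of this map has degree $k>0$ on the Grassmannian of lines in $P_z$. So a component of its zero divisor dominates $\bar Z$. The lines in this divisor cover $P_z$, so by Lemma~\ref{position}(1) it is not contracted. It therefore dominates the divisor of lines meeting one such $\Sigma$.

At a line $\ell$ through $p\in\Sigma$, the conormal direction of this divisor is $p\otimes\nu$, where $\nu$ is the hyperplane spanned by $\ell$ and $T_p\Sigma$. At a ramification point this covector kills the variations of $\ell$ inside $P_z$. So $\nu\in\P(N_z)$. It follows that the dual variety $\Sigma^\vee$ has dimension less than $3k$ and meets every $\P(N_z)$.

A general projection of $\Sigma^\vee$ to $\P^{3k+1}$ is dual to a linear section of $\Sigma$. So $\Sigma^\vee$ has bounded degree, and spans a space of bounded dimension. This space meets every $N_{w\lambda}$, which contradicts Lemma~\ref{position}(2).
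\end{prf}

We use the following consequence of the classification of Lange and Mikhailova~\cite{lm}. Let $d$ be large, and consider an irreducible finite subgroup of $\mathrm O(d)$ generated by reflections and plane rotations. Then one of the following holds:
\begin{itemize}
\item it preserves a decomposition into planes,
\item it is $\mathfrak A_{d+1}$ or $\mathfrak S_{d+1}$ in the standard representation,
\item it lies between the rotation subgroup of $W(D_d)$ and $W(B_d)$.
\end{itemize}
Our generators cannot permute planes, so the first case does not occur for a block.

Each block therefore has a {\em frame\/} of rational vectors $x_1,x_2,\ldots$. These are the vertices of a simplex in the second case, and an orthogonal basis in the third. The group $W$ permutes all frame vectors up to sign. The factor of $W_0$ belonging to a block is $3$-transitive on its frame lines and fixes the other blocks.

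\begin{lem}\label{rankone}
A frame vector $\lambda$ has $k(\lambda)=1$, and $Z\to\bar Z$ has degree one or two. In the second case the covering involution changes the signs of $s$ and $\sigma_\lambda$.
\end{lem}

\begin{prf}
Write $\sigma_i$, $\psi_i$, $N_i$ for the objects attached to $x_i$, and $k=k(\lambda)$. For an orthogonal frame, Lemma~\ref{covariants} gives $\sigma_i^3=0$. For a simplex it gives $\sigma_i^3=\sigma_j^3$ within a block. If $k\geq4$, then $\psi_i$ and $\psi_j$ have the same adjugate on a general four-plane. They then differ by a cube root of unity, contrary to injectivity. If $k=3$ then $N_i=N_j$.

In any case $k\leq3$. There are at most two blocks by Lemma~\ref{blocks}, and five of the $N_i$ are independent by Lemma~\ref{position}. So any three in the same block are independent. This excludes $k=3$.

If some $N_j$ met a space from another block, it would meet all the spaces of that block, which is impossible for $k\leq2$. Thus
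\begin{equation}\label{disjoint}
N_i\cap N_j=0\quad\mbox{for all distinct frame lines.}
\end{equation}
This proves the assertions about $Z\to\bar Z$. It remains to exclude $k=2$. In that case $\sigma_\lambda^2$ descends to $\bar Z$, so $\bar Z$ is not uniruled. It parametrizes lines $l_z=\P(N_z)\subset P^\vee$.

\medskip\noindent{\bf Claim:} There is a family of pairs of distinct intersecting lines $l_z,l_{z'}$, of dimension at least six, which dominates both factors $Z$.

\medskip
This is clear if the lines sweep out a variety of dimension at most four. Assume that they do not. For $x\in N_z$, let $B_x$ be the derivative of $x$ modulo $N_z$, a linear map on $T_zZ$. Then $B_y$ is injective for general $y$.

Since $Z_b$ is Lagrangian, $\sigma_\lambda^{-1}(bB_x,bB_y)=0$ for all $b\in P_z$. Polarizing in $b$ shows that $B_x=B_yJ$, where $\sigma_\lambda(J\xi,\xi)=0$ for all $\xi$. Choose $x=x(z)$ so that $J$ is singular. We have $J\neq0$ because $Z_b$ is generically cut out transversally. So $E=\ker J$ has dimension two, and $\mathrm{im}\,J=E^\perp$. On $E$ we have $dx=\theta y$ modulo $x$, for a linear form $\theta$.

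Suppose that $\theta\neq0$. Then $x(z)$ sweeps out a threefold with affine tangent space $N_z+\mathrm{im}\,B_x$. Let $\xi_0$ span $\ker\theta\subset E$. The point $x$ and this tangent space are constant along $\xi_0$. So $B_y\xi_0\in\mathrm{im}\,B_x$, which gives $\xi_0\in E^\perp$ and hence $E=E^\perp$.

The second fundamental form of the threefold satisfies $\mathrm{II}(y,dx(\xi))=B_y\xi$ modulo $B_yE$. So the kernel of $\mathrm{II}(y,\cd)$ is exactly the direction $y$. Differentiating $\mathrm{II}(y,y)=0$ along $\xi_0$ then gives $B_y\xi_0=0$, a contradiction. Hence $\theta=0$, and $x(z)$ sweeps out a surface. The pairs with $x(z)=x(z')$ prove the claim.

For fixed $z$ the lines $l_{z'}$ in this family do not all lie in one plane, since $\bar Z$ is not uniruled. So the spaces $P_z\cap P_{z'}$ cover a dense subset of $P_z$. The tuples $(z,z',b,\ell)$ with $b\in\ell\subset P_z\cap P_{z'}$ depend on at least $2n-1$ parameters. By Lemma~\ref{position}(1) they dominate the variety of pairs $b\in\ell$. This contradicts~(\ref{disjoint}).
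\end{prf}

\subsection{The space of leaves}

We now have a non-degenerate surface $T=\bar Z\subset P^\vee$. Let $m$ be its degree, and let $\epsilon\in\{1,2\}$ be the degree of $Z\to T$. The surface $T$ is not a cone: $W_0$ moves the frame lines, so the projection $T\to\Pi^\vee$ has a non-linear branch curve.

Let $S$ be the minimal resolution of the normalization of $T$ in $\C(Z)$. Write $\phi:S\to T$ and $L=\phi^*\O(1)$. A curve is {\em contracted\/} if $\phi$ maps it to a point. If $\epsilon=2$, let $\iota$ be the involution and denote its eigenspaces by $\pm$. If $\epsilon=1$, both signs denote the whole space.

Let $C_b\subset S$ be the preimage of the hyperplane $b$, and let $C$ be a general such curve. The map $s:C\to A_b$ makes $V$ a summand of $\H_1(C,\Q)^-$. The latter local system is the Radon transform of a simple perverse sheaf on $T$, so it has only one non-constant summand. Therefore
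\begin{equation}\label{vanishing}
V\cong\ker\bigl(\H_1(C,\Q)^-\to\H_1(S,\Q)^-\bigr).
\end{equation}
The Leray sequence of a pencil now identifies the rational transcendental lattice of $\H^2(S)^-$ with $T_X\otimes\Q$. In particular $\H^0(K_S)^-$ is spanned by the form $\sigma_S$ induced by $\sigma_\lambda$. Adjunction and~(\ref{vanishing}) give $h^0(K_S+L)^-=n+1$. Hence
\begin{equation}\label{adjoint}
h^0(L)^+=n+1,\qquad \H^0(K_S+L)^-=\sigma_S\cdot\H^0(L)^+.
\end{equation}
Let $K$ be the divisor of $\sigma_S$.

\begin{lem}\label{bounded}
We have $m\leq2n+2$, and $K\cdot L$ is bounded.
\end{lem}

\begin{prf}
Let $q=q(S)$, and let $r$ be the rank of $\H^0(K_S)\to\H^0(K_S|_C)$. We first show that $r\geq q-1$. If the Albanese image is a surface, the one-forms generate a rank two subsheaf of $\Omega^1_S|_C$. A general one-form vanishes nowhere as a section of this sheaf, and wedging with it gives the bound.

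If the Albanese image is a curve, let $f\geq1$ be the genus of the fibres. Then $\chi(\O_S)\geq(f-1)(q-1)$, so $p_g\geq f(q-1)$. Also $h^0(K-fL)=0$, since $L$ has degree at least two on a fibre. Each difference $h^0(K-jL)-h^0(K-(j+1)L)$ is at most $r$. So $p_g\leq fr$, as required.

Let $\bar C$ be the normalization of $\phi(C)$, of genus $g$, and let $2w$ be the number of branch points of $C\to\bar C$. We have $h^0(\bar C,L)\leq n+q^+$. We apply Riemann--Roch on $\bar C$ in two cases.
\begin{itemize}
\item If $\epsilon=1$ then $r=1$, $q\leq2$, $g=n+q$, and $h^1(\bar C,L)\geq1$.
\item If $\epsilon=2$ then $g-1+w=n+q^-$, and $h^1(\bar C,L)\geq r-1\geq q-2$.
\end{itemize}
Both give $m+w\leq2n+2$.

Write $m=2n-2+j$, so that $j+w\leq4$. Castelnuovo's bound is $g\leq n+2j$ for $j\geq-1$, and $g\leq n-1+j$ otherwise. Thus $K\cdot L=\epsilon(2g-2+w-m)\leq24$.
\end{prf}

\begin{lem}\label{trivial}
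$S$ is a K3 surface or an abelian surface.
\end{lem}

\begin{prf}
It is enough to show that $KL=0$. Then $K$ is effective, contracted, and relatively nef, so it is zero.

Suppose that $KL>0$, and take a general point of a non-contracted component of $K$. If $\epsilon=1$ it is a base point of $K+L$, by~(\ref{adjoint}). If $\epsilon=2$, then $K+L$ does not embed the length two fibre of $S\to S/\iota$ through it. Reider's theorem~\cite{reider} gives an effective divisor $F$ with $F^2=0$ and $1\leq LF\leq2$. The other alternative with $LF>0$ is $LF=1$ and $F^2=-1$. It does not occur, since a curve that $\phi$ embeds as a line cannot contain that fibre.

By the Hodge index theorem, every divisor $D$ satisfies
\begin{equation}\label{index}
\bigl((DF)L-(LF)D\bigr)^2\leq0.
\end{equation}
Write $K=K_0+\sum E_i$, where $K_0$ comes from the minimal model and the $E_i$ are the total exceptional divisors. Each $E_i$ has positive degree, so their number is bounded. As $L^2$ is large, (\ref{index}) gives $FE_i=FK_0=0$.

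So $F$ comes from the minimal model, and $S$ is not of general type. The classification of surfaces leaves two cases. Either $S$ has an elliptic fibration whose fibres have degree at most two, or $\kappa(S)=1$ and we may shrink $F$ so that $\mu F$ is a multiple fibre, $\mu\geq2$.

\medskip\noindent{\bf Case 1:} The fibres are double covers of lines. Then $\epsilon=2$, the surface $T$ is a scroll over $\bar C$, and $p_g(S)=1$. So $q\leq2$, and the formulae above give $KL/2=n-1+q-m$. If $g=0$ then $q=0$ and $m\geq n-1$. If $g>0$ then $m\geq n+1$, since $T$ is not a cone. Either way $KL\leq0$.

\medskip\noindent{\bf Case 2:} Here $K_0\geq(\mu-1)F$, and $K_0$ is numerically proportional to $F$. Put $f=LF$. We claim that $L-K_0$ is nef.

Otherwise take an irreducible curve $D$ with $LD<K_0D$. Put $x=DF\geq1$, $v=xL-fD$, and $y_i=-vE_i$. Since $F^\perp$ is negative semidefinite, $v^2\leq-\sum y_i^2$. Also $fKD=xKL+\sum y_i$. Adjunction gives
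$$-2f^2\leq-x^2(L^2-2KL)+fxKL+\sum(fy_i-y_i^2),$$
which is impossible for large $L^2$. So $L-K_0$ is nef, and it is big since its square is positive.

Let $B\leq K_0$ be effective, $\iota$-invariant, and numerically proportional to $F$. Kawamata--Viehweg vanishing and~(\ref{adjoint}) give
\begin{equation}\label{euler}
\chi(B,K+L)^-=0,\qquad\mbox{whereas}\qquad\chi(B,K+L)=LB>0.
\end{equation}
For $\epsilon=1$ this is absurd. For $\epsilon=2$ it is absurd if the holomorphic Lefschetz number on $B$ vanishes. If $\iota F\neq F$, take $B=F+\iota F$. If $\iota$ acts freely on $F$, take $B=F$. If $\iota$ has a fixed point on $F$ and acts non-trivially on the base, then $\mu$ is odd. We then take $B=2F$, since $\O(2F)$ has weight one and degree zero on the fixed locus.

Finally, suppose that $\iota$ acts trivially on the base. It is then an inversion on the general fibre, so $\chi(\mu F,K+L)^-=\mu f/2+1$. With $B=(\mu-1)F$, equation~(\ref{euler}) gives $\chi(F,K+L-B)^->f$. But this sheaf has Euler characteristic $f$. It has no $\H^1$, because $\H^1(S,K+L-B)=\H^2(S,K+L-\mu F)=0$. This is a contradiction.
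\end{prf}

\begin{lem}\label{picard}
The space $\NS(S)_\Q^-\cap L^\perp$ is spanned by contracted curves.
\end{lem}

\begin{prf}
A class in this space gives a rational section of $A$, which must be torsion. So the class is a combination of components of the curves $C_b$ lying over divisors in $P$.

By the Kronecker--Castelnuovo theorem, the hyperplane sections of $T$ are irreducible in codimension one, unless $T$ is a scroll. For a scroll they may also consist of a ruling and a section, and a general ruling has irreducible preimage. If any other component split in $S$, we would obtain irreducible curves $D$ with $LD\leq L^2/2$ depending on at least $n-2$ parameters. But such curves have arithmetic genus at most $L^2/8+1<n-2$, and move in families of at most that dimension. So the non-contracted components are $\iota$-invariant when $\epsilon=2$, and there is only one when $\epsilon=1$.
\end{prf}

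If $T$ is ruled by lines then $m=n-1+q\leq n+1$. As $T$ is not a cone, it is therefore never developable. So $T^\vee$ is a component of $\Delta$. Let $\beta$ be the vanishing cycle of a node of $C_b$, for $b\in T^\vee$ general. We call $\beta$ if $\epsilon=1$, and $(1-\iota)\beta$ if $\epsilon=2$, a {\em node cycle\/}. These are conjugate up to sign. We scale~(\ref{vanishing}) so that {\em the node cycles are primitive vectors of $\Lambda$}.

\subsection{Double covers}

Suppose that $\epsilon=2$. When $T$ is a scroll, we call a component of the branch curve {\em horizontal\/} if it is not a ruling. Its tangent hyperplanes define anti-invariant vanishing cycles $\delta\in\H_1(C,\Z)$, which we call {\em tangency cycles\/}.

\begin{lem}\label{prym}
The surface $T$ is a scroll, and no odd multiple of a tangency cycle lies in $\Lambda$.
\end{lem}

\begin{prf}
Take a sequence of counterexamples with $n\to\infty$. We pass to subsequences freely, and construct a vector that violates Lemma~\ref{circle}.

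\medskip\noindent{\bf Step 1: a normal form for $L$.} The lattice $\H^2(S,\Z)$, with its involution and its configuration of contracted $(-2)$-curves, has finitely many isometry types. Abelian surfaces with an anti-symplectic involution likewise have finitely many topological types. We fix the type. By Lemma~\ref{picard} this fixes $N=\NS(S)$. Its orthogonal complement $T_S$ has signature $(2,b_2(X)-4)$. As $X$ is very general, $S$ is very general in the family of such surfaces.

The class $L$ lies in the lattice of invariant classes orthogonal to the contracted curves. By reduction theory, we may assume that it lies in the interior of a fixed rational simplicial cone. Only finitely many root hyperplanes cut this cone. After subdividing, its generators are nef.

We may assume that each coordinate of $L$ is either constant or unbounded. This leaves four cases, in which $c\to\infty$ and $L_0$ is nef.
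\begin{itemize}
\item[(A)] $L=cA_0+L_0$, where $A_0$ is fixed, invariant, nef, and big.
\item[(B)] $L=cF+L_0$, where $L_0$ is fixed, $F$ is the fibre of an elliptic fibration, and $\iota$ acts non-trivially on its base. Then $LF\geq3$.
\item[(C)] As in (B), but $\iota$ acts trivially on the base and $LF\geq4$.
\item[(D)] As in (C), but $LF=2$.
\end{itemize}
In case (D) the surface $T$ is a scroll. So by assumption there is a horizontal component $R$ whose tangency cycles have odd multiples in $\Lambda$.

\medskip\noindent{\bf Step 2: a curve on a special surface.} In case (A), choose a class $D\in T_S$ of negative square. In the other cases, choose an integral class of degree one on $F$ whose projection $D$ to $T_S\otimes\Q$ has negative square. This is where we use $b_2\geq5$.

The directions of the vectors in $T_S^*$ with square in $[-2,0)$ form a discrete set of negative directions. We choose $D$ outside this set. Let $S_0$ be a very general member of the family on which $D$ is algebraic. Every new root on $S_0$ then has a projection to $N_\Q$ of positive square. So $\iota$ is still biregular, nef classes in $N$ remain nef, and no new $(-2)$-curves are orthogonal to them.

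We choose a smooth irreducible curve $\Gamma\subset S_0$ whose class is not in $N$, and a point $y\in\Gamma\cap\iota\Gamma$.

In case (A), take $\Gamma$ general in a base point free multiple of $c_0A_0+D$, with $c_0$ fixed and large. In the other cases $S_0$ has infinitely many classes of sections $E$ outside $N$. In case (C), take $\Gamma$ general in $|2E+jF|$, with $j$ fixed and large. In both cases we can take $y$ to be a general point of $S_0$.

In cases (B) and (D), take $\Gamma$ to be a section. We need $y$ to lie outside any prescribed finite set of fibres, and on the fixed curve over $R$ in case (D). On a K3 surface this holds for all but finitely many of the sections $E+jD$. Indeed, apply Siegel's theorem on integral points over function fields~\cite{lang} to $\Gamma-\iota\Gamma$, respectively to $\Gamma$. On an abelian surface it holds for large $j$, because distinct elliptic curves meet transversally.

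For large $c$, the map $S_0/\iota\to P^\vee$ is then an immersion at the image of $y$. We have $y\neq\iota y$ except in case (D).

\medskip\noindent{\bf Step 3: deforming the curve.} Normalize $\Gamma\cup\iota\Gamma$ away from $y$ and $\iota y$. We obtain a connected curve $C'$ with an equivariant unramified map to $S_0$. Its normal bundle is $\omega_{C'}$, twisted by the sign character. The equivariant obstructions lie in $\H^1(\omega_{C'})^-=0$. So the map deforms to all nearby surfaces $S_t$ in the family. For very general $t$ its image $C_1$ is irreducible, since the class of $\Gamma$ is no longer algebraic.

For large $c$ we can complete $C_1$ to a curve $C_b=C_1+C_2$ in the invariant linear system, with $C_2$ varying holomorphically in $t$.

In case (A), we use Riemann--Roch on the quotient surface. We take $C_2$ to avoid $y$, and to have as a reduced component a general member of a base point free invariant system proportional to $A_0$.

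In the other cases $L-C_1$ has non-negative degree on $F$, and positive degree in case (B). By Serre vanishing on the base, we may take $C_2$ transverse to the fibre through $y$. We also let it contain the preimage of a general fibre of $S_t/\iota$, with multiplicity one. In case (B), we take its horizontal part to be the preimage of a section or of a general multisection. This preimage is irreducible.

In every case $\Gamma$ meets the chosen general component of $C_2$ at an ordinary node $p$. On $S_t$ there is a path in $C_2$ from $p$ to $\iota p$. In case (B) it passes to the horizontal part and back through one more pair of conjugate nodes. Close it up by a path in $C_1$, avoiding all other singular points. This loop lifts to a cycle $\xi$ on a nearby smooth curve $C$.

Consider a general point of $\Delta$ near $b$. If the corresponding curve is smooth near the loop, its vanishing lattice is orthogonal to $\xi$. Otherwise the point lies on $T^\vee$. Its vanishing lattice is then generated by a node cycle at one of our pairs of nodes, and $\xi$ passes through both nodes of the pair. Therefore
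\begin{equation}\label{even}
\xi\cdot\Lambda_b\subset2\Z.
\end{equation}

\medskip\noindent{\bf Step 4: the contradiction.} For each singular point $x$ of the curve $C_b\subset S_0$ that lies on $\Gamma$, let $\beta_x$ be a small circle around $x$ in $\Gamma$. These circles persist on the curves in $S_t$, and $\sum\beta_x=0$ in $\H_1(C,\Z)$. For $x\neq y,\iota y$, the circle $\beta_x$ bounds a disc in the deformation of $C'$. So it vanishes in $\H_1(C_b)$. Among these circles, only $\beta_p$ meets $\xi$.

Put $\gamma=\beta_y$ in case (D), and $\gamma=(1-\iota)\beta_y$ otherwise. In the latter cases $\gamma$ differs from $\beta_y+\beta_{\iota y}$ by at most a small circle on $C_2$. Hence $\gamma$ vanishes in $\H_1(C_b)$, and $\xi\cdot\gamma=\pm1$.

By the local invariant cycle theorem, $\gamma$ is orthogonal to the invariants at $b$. It is itself invariant, since it is represented in the smooth locus of $C_b$. Finally $\beta_y$ lies in the Milnor lattice of the plane curve singularity at $y$. Morsifying by linear forms shows that $\gamma$ is an integral combination of node cycles, or in case (D) of tangency cycles of $R$.

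This description of $\gamma$, $\xi$, and the local vanishing cycles depends only on the topological type of the family of curves with its involution. That type is constant on a Zariski open set of surfaces. So the description also holds for $S$, and gives~(\ref{even}) for its lattice $\Lambda$. An odd multiple of $\gamma$ lies in $\Lambda$, hence in $\Lambda_b$ by Lemma~\ref{circle}. This contradicts~(\ref{even}).
\end{prf}

\begin{lem}\label{scroll}
There is an odd integer $a$ with $a\Lambda\subset2\H_1(C,\Z)$.
\end{lem}

\begin{prf}
We work over $\Z_{(2)}$, and by Lemma~\ref{generate} it suffices to check the vanishing lattices. The scroll $T$ is smooth. If $S$ is a K3 surface it has minimal degree, and if $S$ is abelian it is embedded by a class of large degree on the base.

A tangent hyperplane section contains a ruling. The two nodes above its singular point have opposite vanishing cycles, so the node cycle is $2\beta$. The tangency cycles are dealt with by Lemma~\ref{prym}. By the Picard--Lefschetz formula, that lemma also shows that $\delta\cdot\Lambda\subset2\Z_{(2)}$ for every tangency cycle $\delta$.

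The remaining components of $\Delta$ correspond to the double and triple points of the branch curve. There two or three branch points of $C\to\bar C$ collide. Modulo two, a primitive vanishing cycle $v\in\H_1(C,\Z)$ encloses two of them, and at least one of these lies on a horizontal component. That component has large degree, and its tangencies permute its branch points transitively. So $\delta\cdot v$ is odd for some $\delta$. Hence only even multiples of $v$ can lie in $\Lambda$.
\end{prf}

\subsection{The torsor}

We are left with $\epsilon=1$ and with scrolls. In both cases $P=|L|$, and $V$ is the kernel of $\H_1(C,\Q)\to\H_1(S,\Q)$.

If $\epsilon=1$, then $T$ is the contraction of $S$, embedded by $|L|$; this follows from Saint-Donat's and Reider's theorems. It has Picard number one by Lemma~\ref{picard}. The hyperplanes through a singular point of type $D$ or $E$ would give monodromy of starred Kodaira type, which Section 2.2 excludes. So the singular points have types $A_{m_i-1}$. The hyperplanes through such a point have vanishing cycle $\delta_i$ and monodromy $x\mapsto x\pm m_i(x\cdot\delta_i)\delta_i$.

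\begin{lem}\label{lattice}
Let $\epsilon=1$. Some irreducible hyperplane section has a node at each singular point of $T$ and is smooth elsewhere. Moreover
$$\ker\bigl(\H_1(C,\Z)\to\H_1(T^{\rm reg},\Z)\bigr)\subset\Lambda\subset\H_1(C,\Z).$$
\end{lem}

\begin{prf}
If $T$ is smooth, use Lemma~\ref{generate} and the Lefschetz theorem. Otherwise $S$ is a K3 surface; let $E$ be the reduced exceptional divisor. Since $T$ has Picard number one and bounded local class groups, the minimal degree of a curve on $T$ tends to infinity with $n$. So the Hodge index theorem shows that $L-E$ is nef and big, and has large degree on every elliptic pencil. It is therefore base point free. A general member gives the required section.

Choose the cycles $\delta_i$ at this section. They are disjoint and form part of a basis of $\H_1(C,\Z)$. The monodromy group is generated by their transvections and by those of the node cycles. So the $\delta_i$ and the node cycles span a monodromy invariant lattice. It contains all vanishing cycles, and therefore equals $\H_1(C,\Z)$.

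By unimodularity, some combination of node cycles has intersection number one with $\delta_i$. The Picard--Lefschetz formulae now show that $m_i\delta_i\in\Lambda$ and that $\Lambda\cap\Q\delta_i\subset\Z\delta_i$. The second inclusion follows from Lemma~\ref{generate}. The first holds because a pencil shows that the kernel is generated by the node cycles and the conjugates of the $m_i\delta_i$.
\end{prf}

This inclusion, or multiplication by $a/2$ in the case of a scroll, defines a homomorphism from $A$ to the relative Jacobian of $|L|$.

\begin{lem}\label{torsor}
After a Tate--Shafarevich deformation by a class in $T_X\otimes\Q$, the torsor induced from $X$ is the N\'eron model of $\Pic^j$ over $P'$, for some $j$.
\end{lem}

\begin{prf}
We may shrink $P'$ in codimension two. The torsor has finite order, so it comes from a class in $\H^1(P',\mathcal F)$, where $\mathcal F=j_*\H^1(C,\Q/\Z)$ is the torsion subsheaf of the N\'eron model.

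Let $S^\circ$ be the complement of the contracted curves. Let $Y$ consist of the pairs $(x,b)$ with $x\in S^\circ\cap C_b$. For a scroll, we omit the pairs for which $b$ contains the ruling through $\phi(x)$. Thus $Y$ is a projective or affine bundle over $S^\circ$. The fibres of $f:Y\to P$ are reduced and irreducible in codimension one, so $\mathcal F=R^1f_*\Q/\Z$ on $P'$.

In codimension two the fibres still have a reduced component. For $\epsilon=1$, this is because the conormal variety is birational to $T^\vee$, so the hyperplanes tangent along a curve have codimension at least three. For a scroll it can fail only if $b$ contains a horizontal branch component, and these have large degree.

Put $Y'=f^{-1}(P')$. Taking residues along $P\setminus P'$, we see that $\H^3(P',\Q/\Z)$ injects into $\H^3(Y',\Q/\Z)$. So our class survives in the Leray spectral sequence, and comes from $\H^2(Y',\Q/\Z)=\H^2(Y,\Q/\Z)$. Modulo classes from $P$ it comes from $S^\circ$. It extends to $S$, since the contracted curves form trees of rational curves.

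Lift it to $B\in\H^2(S,\Q)$, so that $B\cdot L\in\Z$. The algebraic part of $B$ defines the torsor of roots of a line bundle, which induces some $\Pic^j$. The transcendental part lies in $T_S\otimes\Q=T_X\otimes\Q$. This identification was made on a general line. It holds on $P'$, because restriction of $\H^1(P',j_*V)$ to that line is injective. The opposite Tate--Shafarevich deformation removes this part.
\end{prf}

We can now prove Theorem~\ref{main}.

\begin{prf}
Along a component of $\Delta$, monodromy permutes the components of the fibre of $X$ transitively. It acts trivially on the components of the N\'eron model of $\Pic^j$. Indeed these are classes of multidegrees, and the components of $C_b$ are distinguished by their classes on $S$. By Lemma~\ref{torsor}, the map from the component group of $A$ to that of the Jacobian must be zero.

For a scroll, the latter group along $T^\vee$ is $\Z\beta/2\Z\beta$. The node cycle $2\beta$ maps to its generator $a\beta$. So scrolls do not occur, and $\epsilon=1$.

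At a singular point of $T$ the component group of the Jacobian is $\Z\delta_i/m_i\Z\delta_i$. So the vanishing lattice of $X$ there is $m_i\Z\delta_i$. Applying Lemma~\ref{circle} to the section of Lemma~\ref{lattice}, we get
$$\Lambda\cap\bigoplus\Z\delta_i=\bigoplus m_i\Z\delta_i.$$
Hence $\bigoplus\Z/m_i$ injects into $\H_1(T^{\rm reg},\Z)$. But $\H_1(T^{\rm reg},\Z)$ is the cokernel of $\H_2(S,\Z)\to\bigoplus\Z/m_i$. If this map were zero, the dual of the exceptional root lattice would be integral, which is false for a non-zero sum of lattices of type $A$. So $T=S$ is smooth.

By Lemma~\ref{generate}, $\Lambda$ is now the kernel of $\H_1(C,\Z)\to\H_1(S,\Z)$, and $\Delta$ is the dual variety of $S$. Replace $X$ by the deformation in Lemma~\ref{torsor}. If $S$ is a K3 surface, the smooth locus of $\pi$ over $P'$ is $\Pic^j$. If $S$ is abelian, it is a subtorsor of $\Pic^j$ under the kernel of the sum map. Since every holomorphic map $P'\to S$ is constant, it is a fibre of the sum map.

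The complement of this locus in $X$ has codimension two, so the identification extends to a birational map. Thus $X$ is birational over $P$ to one of the spaces of Section 2.1, and the Mukai vector must be primitive. This space is a Debarre system with $\deg\Delta=6n+6$, or a Beauville--Mukai system with $\deg\Delta=6n+18$.
\end{prf}

\section{The remaining cases}

Some lower bound on $n$ is necessary, since O'Grady's manifolds have Lagrangian fibrations with $n=3$ and $n=5$. Conjecture~\ref{conjecture} predicts that $n_0=6$ works. Our arguments do not approach this value, mainly because of the estimates in Lemma~\ref{large} and the passage to subsequences in Lemma~\ref{prym}.

The hypothesis $b_2\geq5$ enters only in Step 2 of Lemma~\ref{prym}. For $b_2=4$ and large $n$, we have therefore shown that the fibres would be isogenous to Prym varieties of curves on a rigid surface with an involution. We have not excluded this possibility.

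\end{document}
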